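\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{Remarks}[theorem]{Remarks}

\newcommand{\G}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\Sg}{\Sigma}
\newcommand{\Om}{\Omega}
\newcommand{\g}{\gamma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\M}{\mathbb M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
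\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\newcommand{\bt}{\bar\otimes}

\begin{document}

\title{Simple W$^*$-superrigid groups arising from amalgamated free products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every countable group embeds into a finitely generated \emph{simple} group $\G$ which is W$^*$-superrigid: every isomorphism between an amplification of $L(\G)$ and the von Neumann algebra of an \emph{arbitrary} countable group comes from a group isomorphism. Our groups are amalgamated free products over a free group of infinite rank. To our knowledge they are the first simple W$^*$-superrigid groups. As a consequence we obtain continuum many finitely generated simple groups that are remembered by their II$_1$ factors and by their reduced C$^*$-algebras.
\end{abstract}

\maketitle

\section{Introduction}

A central problem in the theory of II$_1$ factors is to decide when a countable group $\G$ can be reconstructed from its von Neumann algebra $L(\G)$. The group is called \emph{W$^*$-superrigid} if $L(\G)\cong L(\La)$ forces $\G\cong\La$ for every countable group $\La$. By Connes' theorem \cite{Co76} this never happens for infinite amenable icc groups. Using Popa's deformation/rigidity theory, Ioana, Popa and Vaes found the first W$^*$-superrigid groups among generalized wreath products \cite{IPV10}, and Berbec and Vaes added the left-right wreath products \cite{BV12}. Chifan and Ioana then produced W$^*$-superrigid amalgamated free products \cite{CI17}, and Chifan, Ioana, Osin and Sun obtained examples with property (T) \cite{CIOS21}. Further examples appear in \cite{DV24,CD26}. Very recently, it was shown that property (T) alone does not imply W$^*$-superrigidity (see \cite{Zh26}), while superrigidity was announced for icc groups commensurable with property (T) lattices over local fields of characteristic zero \cite{OAI26}.

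As far as we know, none of the W$^*$-superrigid groups in the literature is simple. Wreath and wreath-like products are built around a normal subgroup, and finitely generated virtually linear groups are residually finite. For simple groups the available results concern indecomposability. Chifan, de Santiago and Sucpikarnon proved that the simple amalgams of Camm and of Burger--Mozes give prime factors \cite{CdSS17}, and the same holds for Thompson's groups $T$ and $V$ \cite{DdSK23}.

\subsection{Statements of main results}
The method of \cite{CdSS17} has two steps. First, commuting subalgebras are located inside an amalgamated free product factor by Bass--Serre type arguments. Second, an identification of a \emph{corner} of one of them with the algebra of a subgroup is promoted to a unitary conjugacy. In \cite{CdSS17} the subgroup lies in the given amalgam, and the outcome is a classification of tensor decompositions. In this paper we carry out these two steps for subgroups of an unknown group $\La$ with the same factor. This leads to simple W$^*$-superrigid groups, with no restriction on their subgroups.

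\begin{main}\label{A}
Every countable group embeds into a finitely generated simple icc group $\G$ with the following property. Let $\La$ be any countable group, let $t>0$, and let $\theta:L(\G)^t\to L(\La)$ be a $*$-isomorphism. Then $t=1$, and there are a group isomorphism $\delta:\G\to\La$ and a unitary $w\in L(\La)$ such that
\begin{equation}
\theta(u_\g)=w\,v_{\delta(\g)}\,w^*\quad\text{for all }\g\in\G.
\end{equation}
\end{main}

To describe the groups, fix a torsion-free non-elementary hyperbolic group $K$ with property (T), for instance a torsion-free cocompact lattice in $Sp(2,1)$. Let
$$G=(\Z/2\Z)^{(K)}\rtimes(K\times K),\qquad (k_1,k_2)\cdot k=k_1kk_2^{-1},$$
be the left-right wreath product. Given an infinite icc group $C$, we denote by $\mathcal T_C$ the class of all amalgams
\begin{equation}\label{class}
\G=\G_1\ast_\Sg\G_2,\qquad \G_1=G\ast(C\times\F_2)\ast\F,\qquad \F\text{ and }\G_2\text{ countable free groups}.
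\end{equation}
The core $\Sg$ is free, being a subgroup of $\G_2$. Its position in $\G_1$ and $\G_2$ is arbitrary. This freedom matters, since in a simple amalgam the core must be very far from malnormal. Our analytic result shows that the subgroup $G$ is always visible in $L(\G)$.

\begin{main}\label{B}
Let $\G\in\mathcal T_C$ and assume that $L(\G)^t=L(\La)$ for a countable group $\La$ and some $t>0$. Then $t=1$, and there are a unitary $w\in L(\La)$, an injective homomorphism $\delta:G\to\La$ and a character $\omega$ of $G$ such that $u_g=\omega(g)wv_{\delta(g)}w^*$ for all $g\in G$.
\end{main}

The group theoretic counterpart provides simple members of $\mathcal T_C$ in which $G$ controls the whole group.

\begin{main}\label{Cthm}
For every infinite icc group $C$ there exist a simple group $\G\in\mathcal T_C$, an element $a\in\G$ and a subgroup $F<G$ such that
\begin{enumerate}
\item $\G$ is generated by $G$ and $a$;
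\item $a^{-1}Fa<G$;
\item every finite index subgroup of $F$ has trivial centralizer in $\G$.
\end{enumerate}
\end{main}

As an application we obtain the following.

\begin{mcor}\label{D}
There are $2^{\aleph_0}$ finitely generated simple groups $\G$ whose factors are pairwise not stably isomorphic and which satisfy:
\begin{enumerate}
\item[a)] $L(\G)$ has trivial fundamental group and ${\rm Out}(L(\G))\cong{\rm Out}(\G)$;
\item[b)] if $C^*_r(\G)\cong C^*_r(\La)$ for a countable group $\La$, then $\G\cong\La$.
\end{enumerate}
\end{mcor}

\subsection{Comments on the proof of Theorem \ref{A}}
Let $\Delta$ be the comultiplication associated with $\La$. The two copies of $K$ in $G$ generate commuting property (T) factors. We locate their images under $\Delta$ in the amalgam and apply Ioana's ultrapower technique \cite{Io11,DHI16}. This gives a subgroup $\Theta<\La$ whose algebra contains a corner of one copy of $L(K)$. The use of $\Delta$ goes back to \cite{IPV10}, and its use in amalgams to \cite{CI17}.

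The main point is to pass from this corner to an equality $L(G)^t=L(\Om)$ for a subgroup $\Om<\La$. The finite index arguments of \cite{CdSS17} do not apply directly, since $\Theta$ and its centralizer generate a subgroup of infinite index. We replace them with a dimension count for bimodules, which only uses that $G$ meets its other conjugates in free groups. The superrigidity of $G$ from \cite{BV12} then gives Theorem \ref{B}.

The idea of obtaining simple groups by amalgamating over a free group of infinite rank is due to Camm \cite{Ca53}. We enlarge the core step by step, using folds in the sense of Stallings \cite{St91}. Each step puts a prescribed generator into the normal closure of a prescribed element, and leaves unchanged the subtree fixed by $F$. Finally, conditions (2) and (3) in Theorem \ref{Cthm} force $u_a$ to be a multiple of an element of $\La$. A similar gluing along an irreducible subgroup is used in \cite{CI17}.

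\subsection{Terminology}
All groups are countable, and all tracial von Neumann algebras have separable predual. The canonical unitaries of $L(\G)$ and $L(\La)$ are denoted by $u_\g$ and $v_h$. We write $\cU(X)$ for the unitary group of $X$, $\M_n$ for the $n\times n$ matrices, $\F(T)$ for the free group on a set $T$, and $C_\La(S)$ for the centralizer of $S$ in $\La$. A group is \emph{Haagerup} if the constant function $1$ is a pointwise limit of positive definite functions vanishing at infinity. Free groups and amenable groups are Haagerup, while infinite groups with property (T) are not.

We write $K_1=K\times 1$ and $K_2=1\times K$, and we let $K_0<K\times K$ be the diagonal subgroup. The generator $\sigma_0$ of the copy of $\Z/2\Z$ indexed by $1\in K$ commutes with $K_0$. The group $G$ is icc and is generated by $K\times K$ and $\sigma_0$.

\section{Intertwining Results for Property (T) Subalgebras}

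In this section $\G$ is an arbitrary group, $N_0$ is a tracial von Neumann algebra, and $\cN=N_0\bt L(\G)$. For a subgroup $S<\G$ we put $\cN_S=N_0\bt L(S)$.

\subsection{Popa's intertwining techniques}
A \emph{finite $X$-$\cN$ bimodule} is a module $\cH=p(\C^n\otimes L^2(\cN))$ together with a normal unital $*$-homomorphism $X\to p(\M_n\otimes\cN)p$. We denote by $\cH[X,S]$ the closed span of the $X$-$\cN_S$ sub-bimodules of $\cH$ that have finite right dimension. It is invariant under every $\cN$-linear operator commuting with $X$, and
\begin{equation}\label{translate}
\cH[X,S]u_\g=\cH[X,\g^{-1}S\g]\quad\text{for all }\g\in\G .
\end{equation}
We say that a subspace $\cK\subset\cH$ \emph{generates} $\cH$ if its translates $\cK u_\g$, $\g\in\G$, span a dense subspace. For a finite set $\cF\subset\G$, let $e_{\cF S}$ be the projection onto $\C^n\otimes L^2(N_0)\otimes\ell^2(\cF S)$.

\begin{theorem}[{\cite[Theorem 2.1 and Corollary 2.3]{Po03}}]\label{popa}
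The following are equivalent, and in this case one writes $X\prec\cN_S$.
\begin{enumerate}
\item $\cH[X,S]\neq0$.
\item $\cH$ contains a nonzero finite $X$-$\cN_S$ bimodule.
\item There is no sequence $x_k\in\cU(X)$ with $\|e_{\cF S}\,x_k\xi\|\to0$ for all $\xi\in\cH$ and all finite $\cF\subset\G$.
\end{enumerate}
\end{theorem}

For subalgebras $X,Q$ of a tracial algebra $N$, the relation $X\prec Q$ is defined in the same way using ${}_XL^2(N)_Q$. Equivalently, there are projections $x\in X$ and $q\in Q$, a normal unital $*$-homomorphism $\phi:xXx\to qQq$ and a nonzero partial isometry $v\in qNx$ such that $\phi(y)v=vy$ for all $y\in xXx$. For unital subalgebras, $X\prec Q$ implies $Q'\cap N\prec X'\cap N$ \cite[Lemma 3.5]{Va07}.

The next lemma is a variant of \cite[Lemmas 2.5 and 2.7]{Va10}.

\begin{lem}\label{orth}
If $S,S'<\G$ and $\cH[X,S\cap S']=0$, then $\cH[X,S]\perp\cH[X,S']$.
\end{lem}

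\begin{proof}
Let $\cK$ be an $X$-$\cN_S$ sub-bimodule of finite right dimension. Its projection $e_\cK$ has finite trace in the commutant of the right $\cN_S$-action. For a right bounded vector $\xi\in\cK$ there is a constant $c$ such that
$$\|(1-e_{\cF S})x\xi\|^2\leq c\,{\rm Tr}\big((1-e_{\cF S})e_\cK\big)\quad\text{for all }x\in\cU(X).$$
By density, $\sup_{x\in\cU(X)}\|(1-e_{\cF S})x\xi\|\to0$ as $\cF$ increases to $\G$, for every $\xi\in\cH[X,S]$.

Let $\xi\in\cH[X,S]$ and $\eta\in\cH[X,S']$ be unit vectors and let $\varepsilon>0$. Choose $\cF$ so that the corresponding suprema for $\xi$ and $\eta$ are below $\varepsilon$. There is a finite set $\cF'$ with $\cF S\cap\cF S'\subset\cF'(S\cap S')$. For every $x\in\cU(X)$ we get
$$|\langle\xi,\eta\rangle|\leq2\varepsilon+|\langle e_{\cF S}\,x\xi,e_{\cF S'}\,x\eta\rangle|\leq 2\varepsilon+\|e_{\cF'(S\cap S')}\,x\xi\|.$$
By Theorem \ref{popa} the last term can be made arbitrarily small.
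\end{proof}

\subsection{Locating property (T) factors}
We collect several known results in the form in which we use them. By Theorem \ref{popa}(2) they can be applied in succession.

\begin{prop}\label{locate}
Let $X$ be a II$_1$ factor with property (T) and let $\cH$ be a nonzero finite $X$-$\cN$ bimodule.
\begin{enumerate}
\item If $\G$ is Haagerup, then $\cH[X,1]\neq0$.
\item If $\G$ is the increasing union of subgroups $S_k$, then $\cH[X,S_k]\neq0$ for some $k$.
\item If $\G=S_1\ast_{S_0}S_2$, then $\cH[X,S_i]\neq0$ for some $i\in\{1,2\}$.
\item If $\G=(\Z/2\Z)\wr K$, then $\cH[X,K]\neq0$.
\item If $X=X_1\bt X_2$ with $X_1,X_2$ property (T) II$_1$ factors, and $\pi:\G\to K$ is an epimorphism, then $\cH[X_i,\ker\pi]\neq0$ for some $i\in\{1,2\}$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose normalized positive definite functions $\varphi_k$ on $\G$ converge pointwise to $1$. By property (T), the associated multipliers converge to the identity uniformly in $\|\cdot\|_2$ on $\cU(X)$ \cite[Section 4]{Po01}. Taking $\varphi_k\in c_0(\G)$, respectively $\varphi_k=1_{S_k}$, we obtain (1) and (2) from Theorem \ref{popa}(3).

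Part (3) is the Ioana--Peterson--Popa theorem on rigid subalgebras of amalgamated free products \cite[Theorem 4.3]{IPP05}; see also \cite[Theorem 5.4]{PV09}.

In case (4), Popa's rigidity theorem for Bernoulli shifts, in the form \cite[Theorem 4.2 and Corollary 4.3]{IPV10}, gives $X\prec\cN_K$ or $X\prec\cN_{(\Z/2\Z)^{(K)}}$. In the second case (1) gives $X\prec N_0$, so again $X\prec \cN_K$.

For (5), define $\rho:\cN\to\cN\bt L(K)$ by $\rho(y\otimes u_\g)=y\otimes u_\g\otimes u_{\pi(\g)}$. Comparing Fourier coefficients in Theorem \ref{popa}(3) shows that $\rho(X_i)\prec\cN\otimes1$ if and only if $X_i\prec\cN_{\ker\pi}$. Assume $\rho(X_1)\nprec\cN\otimes 1$. By \cite[Corollary F.14]{BO08} there is an abelian subalgebra $X_0\subset\rho(X_1)$ with $X_0\nprec\cN\otimes1$. Since $K$ is hyperbolic, \cite[Theorem 1.4]{PV12} shows that the normalizer of $X_0$ is amenable relative to $\cN\otimes 1$. In particular this holds for $\rho(X_2)$. Thus the basic construction over $\cN\otimes1$ has almost $\rho(X_2)$-central vectors. By property (T) it has a nonzero central vector, and so $\rho(X_2)\prec\cN\otimes1$.
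\end{proof}

\subsection{Subgroups with Haagerup self-intersections}

\begin{defn}
A subgroup $S<\G$ is \emph{Haagerup-malnormal} if $S\cap\g S\g^{-1}$ is Haagerup for all $\g\in\G\setminus S$. We say that $X$ is \emph{thick} on $\cH$ if $\cH[X,S_0]=0$ for every Haagerup subgroup $S_0<\G$.
\end{defn}

\begin{lem}\label{thick}
The algebra $X$ is thick on $\cH$ in each of the following cases:
\begin{enumerate}
\item $X$ is a II$_1$ factor with property (T) and $\cH[X,1]=0$;
\item $N_0=\C$ and $X=L(\Theta)$ for a group $\Theta$ which is not Haagerup.
\end{enumerate}
\end{lem}

\begin{proof}
Case (1) follows from Proposition \ref{locate}(1). In case (2), suppose $\cH[X,S_0]\neq0$ with $S_0$ Haagerup. We get a nonzero normal $*$-homomorphism $\phi:L(\Theta)\to\M_m\otimes L(S_0)$. Let $\Phi_k$ be unital completely positive multipliers on $\M_m\otimes L(S_0)$ which are compact on $L^2$ and converge pointwise to the identity. The functions
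$$\psi_k(h)=\tau\big(\phi(v_h)^*\Phi_k(\phi(v_h))\big)/\tau(\phi(1))$$
are positive definite on $\Theta$ and converge pointwise to $1$. As $\phi$ is normal, $\phi(v_h)\to0$ weakly when $h\to\infty$. Hence $\psi_k\in c_0(\Theta)$, and $\Theta$ is Haagerup, a contradiction.
\end{proof}

The following dimension count is our substitute for finite index. It is close in spirit to the control of quasi-normalizers in \cite[Theorem 1.1]{IPP05}.

\begin{prop}\label{unique}
Assume that $S<\G$ is Haagerup-malnormal and that $X$ is thick on $\cH$. Put $\cK=\cH[X,S]$.
\begin{enumerate}
\item The subspaces $\cK u_\g$, $S\g\in S\backslash\G$, are mutually orthogonal.
\item $\dim_{\cN_S}\cK\leq\dim_\cN\cH<\infty$, with equality if $\cK$ generates $\cH$.
\item If a closed right $\cN_S$-submodule $\cK_0\subset\cK$ generates $\cH$, then $\cK_0=\cK$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (1) follows from \eqref{translate} and Lemma \ref{orth}. By (1), multiplication defines an $\cN$-linear isometry $\cK\otimes_{\cN_S}L^2(\cN)\to\cH$, which is onto if $\cK$ generates $\cH$. Induction preserves dimension, so (2) follows. For (3), note that $\cK\ominus\cK_0$ is orthogonal to every translate of $\cK_0$.
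\end{proof}

\subsection{The comultiplication}
Let $\La$ be an icc group and $N=L(\La)$. Define $\Delta:N\to N\bt N$ by $\Delta(v_h)=v_h\otimes v_h$. Then $(\tau\otimes{\rm id})\Delta(y)=\tau(y)1$ for all $y\in N$. Moreover, $\Delta(X)\nprec N\otimes1$ for every diffuse, possibly non-unital, subalgebra $X\subset N$ \cite[Proposition 7.2]{IPV10}. We will use the following form of the ultrapower technique from \cite{Io11}.

\begin{theorem}[{\cite[Theorem 4.1]{DHI16}}]\label{ultra}
Let $X,Q\subset N$ be von Neumann subalgebras with $\Delta(X)\prec N\bt Q$. Then there is a decreasing sequence of subgroups $\La_k<\La$ such that $X\prec L(\La_k)$ for all $k$ and $Q'\cap N\prec L\big(\bigcup_kC_\La(\La_k)\big)$.
\end{theorem}

\section{Simple Amalgamated Free Product Groups}

In this section we prove Theorem \ref{Cthm}. We start with a normal form lemma and with the choice of a free subgroup of $G$.

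\begin{lem}\label{normalform}
Let $E<Q$ be groups and let $w_j=b_jt_jc_j^{-1}\in Q\ast\F(T)$, $j\in J$, where $b_j,c_j\in Q$ and $t_j\in T$. Assume that $Eb_i\neq Eb_j$ and $Ec_i\neq Ec_j$ whenever $i\neq j$ and $t_i=t_j$. Let $E'$ be the group generated by $E$ and the $w_j$. Then:
\begin{enumerate}
\item $E'=E\ast\F(\{w_j\}_{j\in J})$ and $E'\cap Q=E$;
\item if $1\neq L<Q$ and $\g\in Q\ast\F(T)$ satisfy $\g L\g^{-1}<E'$, then $\g\in E'\g'$ for some $\g'\in Q$ with $\g'L\g'^{-1}<E$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider a reduced word $e_0w_{j_1}^{\pm1}e_1\cdots w_{j_m}^{\pm1}e_m$ with $e_l\in E$. Two consecutive letters from $T$ can cancel only inside a subword $w_iew_j^{-1}$ with $t_i=t_j$ and $ec_j=c_i$, or inside a subword $w_i^{-1}ew_j$ with $t_i=t_j$ and $eb_j=b_i$. In both cases $i=j$ and $e=1$, which is excluded. So the normal form of the word contains exactly $m$ letters from $T^{\pm1}$. This proves (1).

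For (2), take $1\neq q\in L$. The powers of $\g q\g^{-1}$ contain boundedly many letters from $T^{\pm1}$, hence boundedly many letters $w_j^{\pm1}$. Therefore $\g q\g^{-1}=ses^{-1}$ with $s\in E'$ and $e\in E$. Free factors are malnormal, so $\g'=s^{-1}\g\in Q$. Finally $\g'L\g'^{-1}<E'\cap Q=E$.
\end{proof}

When applying the lemma, we call $(b_j,c_j)$ a \emph{pair of the letter $t_j$}.

\begin{lem}\label{reservoir}
There is a free subgroup $R<G$ with basis $\{y_0,z_0,y_1,z_1\}\sqcup T_2$, where $T_2$ is infinite, with the following property. If $L<\langle y_0,z_0,y_1,z_1\rangle$ is nonabelian and $\g\in G$ satisfies $\g L\g^{-1}<R$, then $\g\in R$.
\end{lem}

\begin{proof}
By \cite[Theorem 2.24 and Proposition 4.33]{DGO11}, the torsion-free group $K$ contains a malnormal free subgroup of rank $12$. Write it as $\alpha_1(\F_6)\ast\alpha_2(\F_6)$, with $\alpha_1,\alpha_2$ injective. Each $\alpha_i(\F_6)$ is malnormal in $K$, and no nontrivial element of one is conjugate to an element of the other. View $\F_6$ as a subgroup of $K\times K$ through $(\alpha_1,\alpha_2)$. It then acts freely on $K$.

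Let $L<\F_6$ be nonabelian and let $\g=\sigma(k_1,k_2)\in G$, with $\sigma\in(\Z/2\Z)^{(K)}$, satisfy $\g L\g^{-1}<\F_6$. Projecting to the two copies of $K$ gives $k_i=\alpha_i(f_i)$, where $f_1^{-1}f_2$ centralizes $L$. Hence $f_1=f_2$. It follows that $\sigma$ commutes with $f_1Lf_1^{-1}$. This group has infinite orbits on $K$, so $\sigma$ is trivial and $\g\in\F_6$.

Now write $\F_6=\F_4\ast\F_2$ and put $R=\F_4\ast\F(T_2)$, where $\F(T_2)<\F_2$ has infinite rank. Let $y_0,z_0,y_1,z_1$ be a basis of $\F_4$. If $L<\F_4$ and $\g\in\F_6$ satisfy $\g L\g^{-1}<R$, then normal forms in $\F_4\ast\F_2$ show that all syllables of $\g$ lie in $\F_4\cup\F(T_2)$. Thus $\g\in R$.
\end{proof}

\subsection{Enlarging the core}

\begin{defn}
An amalgam $\G_1\ast_\Sg\G_2$ is \emph{admissible} if, for $i=1,2$, it is equipped with decompositions
$$\G_i=Q_i\ast\F(T_i),\qquad\Sg=E_i\ast\F(T_i),$$
where $T_i\subset\Sg$ is infinite and $E_i<Q_i$ has infinite index.
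\end{defn}

Moving finitely many letters of $T_i$ into $Q_i$ and $E_i$ preserves admissibility. We may therefore assume that any given finite subset of $\G_i$ lies in $Q_i$.

\begin{prop}\label{step}
Let $\G=\G_1\ast_\Sg\G_2$ be admissible, let $1\neq g\in\G$, and let $r\in\G_1\cup\G_2$. Then there is an admissible amalgam $\G^+=\G_1^+\ast_{\Sg^+}\G_2^+$, with compatible inclusions $\Sg<\Sg^+$ and $Q_i<Q_i^+$, such that:
\begin{enumerate}
\item $\G_i^+$ is the free product of $\G_i$ with a free group;
\item the natural homomorphism $\G\to\G^+$ is onto;
\item in $\G^+$, the element $r$ belongs to the normal closure of $g$;
\item if $1\neq L<Q_i$ and $\g\in\G_i^+$ satisfy $\g L\g^{-1}<\Sg^+$, then $\g\in\Sg^+\g'$ for some $\g'\in\G_i$ with $\g'L\g'^{-1}<\Sg$.
\end{enumerate}
\end{prop}

\begin{proof}
By symmetry we can assume $r\in\G_1$. We may replace $g$ by any nontrivial element of its normal closure.

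If $g\in\Sg$, we can assume $g\in Q_1$. For $t\in T_1$ and $s\in Q_1\setminus E_1$ we then have $s^{-1}t^{-1}gts\in\G_1\setminus\Sg$. If $g\in\G_i\setminus\Sg$, its commutator with an element of $\G_{3-i}\setminus\Sg$ is cyclically reduced of length $4$. Hence, after conjugating and inverting if necessary, we can assume that
$$g=s_1s_2\cdots s_n,\qquad n\geq2\text{ even},$$
with $s_j\in Q_1\setminus\Sg$ for odd $j$ and $s_j\in Q_2\setminus\Sg$ for even $j$. We can also assume $r\in Q_1$.

Choose distinct letters $t,x_0,x_0'\in T_1$. Since $[Q_1:E_1]=\infty$, we can choose $b,b'\in Q_1$ so that the cosets $E_1,E_1b,E_1b'$ are distinct, and the cosets $E_1,E_1b,E_1b'r$ are distinct. Introduce new letters $x_j,x_j'$ for $1\leq j\leq n$, and put
\begin{align*}
\Sg^+&=\Sg\ast\F(x_j,x_j'\,:\,1\leq j\leq n),\\
\G_1^+&=\G_1\ast\F(x_j,x'_j\,:\,0<j<n,\ j\text{ even}),\\
\G_2^+&=\G_2\ast\F(x_j,x_j'\,:\,j\text{ odd}).
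\end{align*}
We extend the inclusions $\Sg<\G_i$ to homomorphisms $\Sg^+\to\G_i^+$. Every new letter occurring in the definition of $\G_i^+$ is sent to itself. For $j$ odd in $\G_1^+$, and for $j$ even in $\G_2^+$, we set
\begin{equation}\label{fold}
x_j\mapsto s_j^{-1}x_{j-1}s_j,\qquad x'_j\mapsto s_j^{-1}x'_{j-1}s_j.
\end{equation}
It remains to define the images of $x_n$ and $x_n'$ in $\G_1^+$. We set
\begin{equation}\label{close}
x_n\mapsto x_0\,btb^{-1},\qquad x_n'\mapsto x_0'\,b't(b'r)^{-1}.
\end{equation}

Both homomorphisms are injective by Lemma \ref{normalform}. For $\G_2^+$ apply it to $\Sg<\G_2$. The letters $x_j$ and $x_j'$, with $j$ odd, have the pairs $(1,1)$ and $(s_{j+1}^{-1},s_{j+1}^{-1})$.

For $\G_1^+$ apply it to $E_1<Q_1$, after replacing the basis elements $x_n,x_n'$ of $\Sg^+$ by $x_0^{-1}x_n$ and $x_0'^{-1}x_n'$. The letter $t$ has the pairs $(1,1)$, $(b,b)$ and $(b',b'r)$. The letters $x_j$ and $x_j'$, with $0\leq j<n$ even, have the pairs $(1,1)$ and $(s_{j+1}^{-1},s_{j+1}^{-1})$. Every other letter has only the pair $(1,1)$. The same two applications of Lemma \ref{normalform} give (4).

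Put $T_1^+=T_1\setminus\{t,x_0,x_0'\}$ and $T_2^+=T_2$. Let $Q_i^+$ be generated by $Q_i$ and the letters of $\G_i^+$ outside $T_i^+$. Let $E_i^+$ be generated by $E_i$ and the elements of $T_i\cup\{x_j,x_j':1\leq j\leq n\}$ outside $T_i^+$. Then $E_i^+<Q_i^+$, and $E_i^+\cap Q_i=E_i$ by Lemma \ref{normalform}(1). So $\G^+$ is admissible, and (1) holds by definition.

By \eqref{fold}, in $\G^+$ we have $x_j=(s_1\cdots s_j)^{-1}x_0(s_1\cdots s_j)$, and likewise for $x_j'$. This gives (2), as well as $x_n=g^{-1}x_0g$ and $x_n'=g^{-1}x_0'g$. Modulo the normal closure of $g$, the relations \eqref{close} therefore become $t=1$ and $tr^{-1}=1$. This proves (3).
\end{proof}

\subsection{Proof of Theorem \ref{Cthm}}
Put $D=C\times\F_2$ and let $R$ be as in Lemma \ref{reservoir}.

\vskip 0.05in
\noindent\emph{The initial amalgam.}
Let $Q_2=\F(a,y_0,z_0)$. For $j\in\Z$ put $y_j=a^{-j}y_0a^j$ and $z_j=a^{-j}z_0a^j$. These elements form a basis of the kernel $J$ of the retraction $Q_2\to\langle a\rangle$. Define
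$$E_2=\langle y_0,\,y_1,\,z_j\ (j\geq0)\rangle,\qquad \G_2^{(0)}=Q_2\ast\F(T_2),\qquad\Sg^{(0)}=E_2\ast\F(T_2).$$
Partition $\{z_j:j\geq2\}$ into an infinite set $T_1$ and two families $\{t_d\}_{d\in D}$ and $\{t_d'\}_{d\in D}$. Put
$$Q_1=G\ast D\ast\F(t_d:d\in D),\qquad \G_1^{(0)}=Q_1\ast\F(T_1).$$
Fix $b\in G\setminus R$ and map $\Sg^{(0)}$ to $\G_1^{(0)}$ as follows. The elements $y_0,z_0,y_1,z_1$ and those of $T_2$ go to the basis elements of $R$ with the same names. The elements of $T_1$ and the $t_d$ go to themselves. Finally,
\begin{equation}\label{absorb}
t_d'\mapsto b\,t_d\,(bd)^{-1}.
\end{equation}
This map is injective by Lemma \ref{normalform}, applied to $R<G\ast D$. With $E_1=\langle R,t_d,t_d'\ (d\in D)\rangle$, the amalgam $\G^{(0)}=\G_1^{(0)}\ast_{\Sg^{(0)}}\G_2^{(0)}$ is admissible.

The subgroup of $\G^{(0)}$ generated by $G$ and $a$ contains $y_0$, $z_0$ and $T_2$. Hence it contains $\G_2^{(0)}$, and in particular $T_1$, $t_d$ and $t_d'$. By \eqref{absorb} it also contains $D$. So $\G^{(0)}=\langle G,a\rangle$. The group $F=\langle y_0,z_0\rangle$ lies in $G$, and so does $a^{-1}Fa=\langle y_1,z_1\rangle$.

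\vskip 0.05in
\noindent\emph{The limit.}
Fix a finite generating set $Y$ of $G$. Enumerate all pairs $(g,r)$ with $g\in\G^{(0)}$ and $r\in Y\cup\{a\}$. Suppose $\G^{(k)}$ has been constructed. If the $k$-th element $g$ has nontrivial image in $\G^{(k)}$, let $\G^{(k+1)}$ be given by Proposition \ref{step} for the $k$-th pair. Otherwise let $\G^{(k+1)}=\G^{(k)}$. Put $\G_i=\bigcup_k\G_i^{(k)}$ and $\Sg=\bigcup_k\Sg^{(k)}$.

The group $\G=\G_1\ast_\Sg\G_2$ is the direct limit of the $\G^{(k)}$. By Proposition \ref{step}(1) it belongs to $\mathcal T_C$. By Proposition \ref{step}(2) it is a quotient of $\G^{(0)}$, which gives conditions (1) and (2) of the theorem. By Proposition \ref{step}(3), the normal closure of any nontrivial element contains $Y\cup\{a\}$. So $\G$ is simple.

\vskip 0.05in
\noindent\emph{Centralizers.}
Let $F'<F$ have finite index. We claim that the subtree of the Bass--Serre tree fixed by $F'$ is the path with vertices $\G_1,\G_2,a\G_1$.

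Let $L$ be $F'$ or $a^{-1}F'a$, and let $\g\in\G_1$ satisfy $\g L\g^{-1}<\Sg$. Since $L$ is finitely generated, this already holds at a finite stage. Applying Proposition \ref{step}(4) repeatedly, and then Lemma \ref{normalform}(2) to the initial amalgam, we get $\g\in\Sg\g'$ with $\g'\in G\ast D$ and $\g'L\g'^{-1}<R$. As $G$ is a free factor, $\g'\in G$. Lemma \ref{reservoir} gives $\g'\in R$, so $\g\in\Sg$. Thus $F'$ fixes exactly one edge at each of the vertices $\G_1$ and $a\G_1$.

Next choose $m\geq1$ with $y_0^m\in F'$, and let $\g\in\G_2$ satisfy $\g y_0^m\g^{-1}\in\Sg$. As before, $\g\in\Sg\g'$ with $\g'\in Q_2$ and $\g'y_0^m\g'^{-1}\in E_2$. Write $\g'=sa^{-j}$ with $s\in J$, so that $sy_j^ms^{-1}\in E_2$. The group $E_2$ is generated by part of the basis of $J$. Abelianizing $J$ gives $j\in\{0,1\}$, and malnormality of free factors gives $s\in E_2$. Hence $\g\in\Sg\cup\Sg a^{-1}$. So the only edges at the vertex $\G_2$ fixed by $F'$ are $\Sg$ and $a\Sg$. This proves the claim.

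An element centralizing $F'$ preserves this path, so it fixes the middle vertex and lies in the free group $\G_2$. Since $F'<\G_2$ is nonabelian, the element is trivial. This proves condition (3). \qed

\section{Identification of the Subgroup $G$}

In this section we prove Theorem \ref{B}. Fix $\G\in\mathcal T_C$ and put $M=L(\G)$.

\begin{lem}\label{commutant}
The subgroup $G<\G$ is Haagerup-malnormal. Moreover, $L(K_1)'\cap M=L(K_2)$ and $L(K\times K)'\cap M=\C1$. In particular, $\G$ is icc.
\end{lem}

\begin{proof}
If $\g\in\G_1\setminus G$, then $G\cap\g G\g^{-1}$ is trivial. If $\g\notin\G_1$, this intersection fixes an edge of the Bass--Serre tree, so it is free.

Suppose $\g\in\G$ centralizes a finite index subgroup of $K_1$. That subgroup is not Haagerup, so $\g\in G$. Since $K$ is icc, and finite index subgroups of $K_1$ have infinite orbits on $K$, we get $\g\in K_2$. This gives the first relative commutant. The second follows because $L(K_2)$ is a factor.
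\end{proof}

We use the following theorem of Berbec and Vaes.

\begin{theorem}[{\cite[Definition A and Theorem B]{BV12}}]\label{BV}
Let $\Om$ be a countable group and assume that $L(\Om)=L(G)^t$ for some $t>0$. Then $t=1$, and there are an isomorphism $\delta:G\to\Om$, a character $\omega$ of $G$ and a unitary $w\in L(\Om)$ such that $u_g=\omega(g)wv_{\delta(g)}w^*$ for all $g\in G$.
\end{theorem}

\begin{notation}\label{setup}
Assume $N=L(\La)=M^t$. Realize $N$ as $p(\M_n\otimes M)p$ with $p\in\M_n\otimes L(K_1)$, and put
$$A=p(\M_n\otimes L(K_1))p,\qquad B=pL(K_2),\qquad P_0=A\bt B,\qquad P=p(\M_n\otimes L(G))p.$$
The factors $A$, $B$ and $P_0$ have property (T). By Lemma \ref{commutant}, $A'\cap N=B$ and $P_0'\cap N=\C1$.

Let $\cH=p(\C^n\otimes L^2(M))$. This is a finite $N$-$M$ bimodule, and $N$ is the commutant of the right $M$-action. The subspace $\cK_*=p(\C^n\otimes\ell^2(G))$ generates $\cH$, has dimension $t$ over $L(G)$, and satisfies
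\begin{equation}\label{stab}
P=\{y\in N\,:\,y\cK_*\subset\cK_*\}.
\end{equation}
Finally, let $\widetilde\cH=L^2(N)\otimes\cH$. This is a finite $N$-$(N\bt M)$ bimodule, with $N$ acting on the left through $\Delta$. By Lemma \ref{thick}(1), every II$_1$ subfactor $X\subset qNq$ with property (T) is thick on $\Delta(q)\widetilde\cH$.

For an infinite icc subgroup $S<\G$, the amplification $L(S)^t$ is a subfactor of $N$, well defined up to unitary conjugacy. For $X\subset N$, the condition $\widetilde\cH[X,S]\neq0$ is equivalent to $\Delta(X)\prec N\bt L(S)^t$.
\end{notation}

\begin{proof}[Proof of Theorem \ref{B}]
We keep Notation \ref{setup} and divide the argument into five claims.

\begin{claim}\label{c1}
The bimodule $\widetilde\cK=\widetilde\cH[P_0,G]$ has finite right dimension and generates $\widetilde\cH$.
\end{claim}

The dimension is finite by Proposition \ref{unique}(2). Let $\widetilde\cH_1$ be the orthogonal complement of all translates of $\widetilde\cK$, and assume it is nonzero. It is a finite $P_0$-$(N\bt M)$ bimodule with $\widetilde\cH_1[P_0,G]=0$, so also $\widetilde\cH_1[P_0,1]=0$.

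Apply Proposition \ref{locate}(3) to the splittings in \eqref{class}, and use Proposition \ref{locate}(1) to rule out the free groups. We get $\widetilde\cH_1[P_0,C\times\F_2]\neq0$. Applying Proposition \ref{locate}(1) with $N_0=N\bt L(C)$ then gives $\Delta(P_0)\prec N\bt L(C)^t$.

The relative commutant of $L(C)^t$ in $N$ contains a unital copy of $L(\F_2)$. So Theorem \ref{ultra} provides decreasing subgroups $\La_k<\La$ with $P_0\prec L(\La_k)$ and $L(\F_2)\prec L(\bigcup_kC_\La(\La_k))$. Passing to relative commutants in the first relation gives $L(C_\La(\La_k))\prec P_0'\cap N=\C1$. Hence each $C_\La(\La_k)$ is finite and their union is amenable. This contradicts the second relation. \hfill$\blacksquare$

\begin{claim}\label{c2}
There are $X\in\{A,B\}$ and commuting subgroups $\La_0,\Theta<\La$ such that $X\prec L(\La_0)$ and $B\prec L(\Theta)$. The group $\Theta$ is not Haagerup.
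\end{claim}

By Claim \ref{c1}, $\widetilde\cH$ contains a nonzero finite $P_0$-$(N\bt L(G))$ bimodule. The epimorphism $G\to K_2$ has kernel $(\Z/2\Z)\wr K_1$. Parts (5) and (4) of Proposition \ref{locate} give $X\in\{A,B\}$ with $\widetilde\cH[X,K_1]\neq0$, that is, $\Delta(X)\prec N\bt A$.

Since $A'\cap N=B$, Theorem \ref{ultra} gives decreasing subgroups $\La_k$ with $X\prec L(\La_k)$ and $B\prec L(\bigcup_kC_\La(\La_k))$. By Proposition \ref{locate}(2), $B\prec L(C_\La(\La_k))$ for some $k$. Take $\La_0=\La_k$ and $\Theta=C_\La(\La_k)$. As $B$ is diffuse with property (T), Proposition \ref{locate}(1) shows that $\Theta$ is not Haagerup. \hfill$\blacksquare$

\vskip 0.05in
So far we only have information about corners. The next claim gives information about the whole algebra $L(\Theta)$.

\begin{claim}\label{c3}
There is a unitary $u\in N$ such that $uL(\Theta)u^*\subset P$.
\end{claim}

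Put $\cK=\cH[L(\Theta),G]$. Let $z\in L(\Theta)'\cap N$ be the projection onto the closed span of the translates of $\cK$. We first show that $z=1$.

Since $X\prec L(\La_0)$, there are projections $x\in X$ and $q\in L(\La_0)$, a normal unital $*$-homomorphism $\phi:xXx\to qL(\La_0)q$ and a nonzero partial isometry $v\in qNx$ with $\phi(y)v=vy$ for all $y\in xXx$. The algebra $X_0=\phi(xXx)$ is a II$_1$ factor with property (T). By Proposition \ref{unique}(2), the bimodule
$$\widetilde\cK_0=\big(\Delta(q)\widetilde\cH\big)[X_0,G]$$
has finite dimension over $N\bt L(G)$. It has two further properties.

First, $\widetilde\cK_0$ contains $\Delta(v)\widetilde\cK$, because $v$ intertwines $xXx$ with $X_0$. By Claim \ref{c1}, the closed span of the translates of $\widetilde\cK_0$ therefore contains $\Delta(vv^*)\widetilde\cH$.

Second, $1\otimes L(\Theta)$ commutes with $\Delta(L(\La_0))$, so it preserves $\widetilde\cK_0$. Thus $\widetilde\cK_0$ is a $(1\otimes L(\Theta))$-$(N\bt L(G))$ bimodule of finite right dimension.

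By the definition of $z$ and Theorem \ref{popa}, there are $y_k\in\cU(L(\Theta))$ such that $\|e_{\cF G}\,y_k\eta\|\to0$ for all $\eta\in(1-z)\cH$ and all finite $\cF\subset\G$. The unitaries $1\otimes y_k$ have the same property on $L^2(N)\otimes(1-z)\cH$. So this space has no nonzero $(1\otimes L(\Theta))$-$(N\bt L(G))$ sub-bimodule of finite right dimension. Hence $(1\otimes(1-z))\widetilde\cK_0=0$. Together with the first property this gives
$$\Delta(vv^*)\leq1\otimes z.$$
Applying $\tau\otimes{\rm id}$ we obtain $\tau(vv^*)1\leq z$, and so $z=1$.

Thus $\cK$ generates $\cH$. By Lemma \ref{thick}(2), $L(\Theta)$ is thick on $\cH$. Proposition \ref{unique} now shows that $\cH$ is the orthogonal sum of the translates of $\cK$ and that $\dim_{L(G)}\cK=t=\dim_{L(G)}\cK_*$. As $L(G)$ is a factor, there is an $L(G)$-linear unitary $\cK\to\cK_*$. It extends to an $M$-linear unitary of $\cH$, that is, to some $u\in\cU(N)$. The algebra $uL(\Theta)u^*$ preserves $\cK_*$, so it lies in $P$ by \eqref{stab}. \hfill$\blacksquare$

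\vskip 0.05in
We will not use $\Delta$ again. Replacing each $v_h$ by $uv_hu^*$, we assume from now on that $L(\Theta)\subset P$. The relation $B\prec L(\Theta)$ still holds. Define
$$\Om=\{h\in\La\,:\,v_h\in P\}.$$
This subgroup contains $\Theta$, so it is not Haagerup, and $B\prec L(\Om)$.

\begin{claim}\label{c4}
The subgroup $\Om<\La$ is Haagerup-malnormal.
\end{claim}

Suppose $\Om_0=\Om\cap h\Om h^{-1}$ is not Haagerup. Both $\cK_*$ and $v_h\cK_*$ are $L(\Om_0)$-$L(G)$ bimodules of finite right dimension. By Lemma \ref{thick}(2) and Proposition \ref{unique}(3) we have $\cH[L(\Om_0),G]=\cK_*$. Hence $v_h\cK_*\subset\cK_*$, and $h\in\Om$ by \eqref{stab}. \hfill$\blacksquare$

\begin{claim}\label{c5}
We have $L(\Om)=P$.
\end{claim}

We now apply Section 2 with $\La$ as the ambient group and $N_0=\C$. The conjugate $\overline\cH$ is a finite $M$-$N$ bimodule, and $M$ is the commutant of the right $N$-action. By Lemma \ref{thick}(1), both $L(K_2)$ and $L(K_0)$ are thick on it. Put $\cL=\overline\cH[L(K_2),\Om]$.

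Since $B\prec L(\Om)$, we have $\cL\neq0$. By Claim \ref{c4} and Proposition \ref{unique}(2), $\cL$ has finite dimension over $L(\Om)$. It is invariant under $L(K\times K)$. The projection onto the closed span of its translates lies in $L(K\times K)'\cap M=\C1$, so $\cL$ generates $\overline\cH$.

As $K_0<K\times K$, we have $\cL\subset\overline\cH[L(K_0),\Om]$. By Proposition \ref{unique}(3) this is an equality. Since $\sigma_0$ commutes with $K_0$, the space $\cL$ is invariant under $u_{\sigma_0}$, and hence under $L(G)$. Therefore $\cL'=p(\C^n\otimes\cL)\subset L^2(N)$ is a nonzero $P$-$L(\Om)$ bimodule of finite right dimension.

By Lemma \ref{thick}(2) and Proposition \ref{unique}(3) we have $L^2(N)[L(\Om),\Om]=\ell^2(\Om)$. As $L(\Om)\subset P$, it follows that $\cL'$ is an $L(\Om)$-sub-bimodule of $\ell^2(\Om)$. So $\cL'=z'\ell^2(\Om)$ for a nonzero central projection $z'\in L(\Om)$. The inclusion $Pz'\subset z'\ell^2(\Om)$ gives $(1-z')Pz'=0$. Since $P$ is a factor, $z'=1$. Thus $P\subset\ell^2(\Om)$, that is, $P=L(\Om)$. \hfill$\blacksquare$

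\vskip 0.05in
We have shown that $L(\Om)=L(G)^t$, after a unitary conjugation. The conclusion follows from Theorem \ref{BV}.
\end{proof}

\section{Applications to Superrigidity of Simple Groups}

\begin{proof}[Proof of Theorem \ref{A}]
Any countable group $C_0$ embeds into the infinite icc group $C=C_0\ast\F_2$. Let $\G\in\mathcal T_C$, $a$ and $F$ be given by Theorem \ref{Cthm}. Then $\G$ is finitely generated, simple and icc, and it contains $C_0$.

Identify $L(\G)^t$ with $L(\La)$ through $\theta$. By Theorem \ref{B} we have $t=1$, and after a unitary conjugation the subgroup
$$\G_0=\{\g\in\G\,:\,u_\g\in\mathbb Tv_h\text{ for some }h\in\La\}$$
contains $G$. For $\g\in\G_0$ write $u_\g=\omega(\g)v_{\delta(\g)}$. Then $\delta:\G_0\to\La$ is an injective homomorphism and $\omega$ is a character. We show that $a\in\G_0$.

For $f\in F$, both $f$ and $a^{-1}fa$ lie in $G$, and $u_fu_au_{a^{-1}fa}^*=u_a$. So the square summable function $h\mapsto|\tau(u_av_h^*)|$ on $\La$ is invariant under the action
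$$f\cdot h=\delta(f)\,h\,\delta(a^{-1}fa)^{-1}.$$
Every point of its support therefore has a finite orbit. Let $h,h'$ be two such points, and let $F'<F$ be a finite index subgroup fixing both. Then $v_{hh'^{-1}}$ commutes with $u_f$ for all $f\in F'$. By Theorem \ref{Cthm}(3), every nontrivial element of $\G$ has infinite $F'$-conjugacy class, so $L(F')'\cap L(\G)=\C1$. Hence $h=h'$. Thus the support is a single point and $a\in\G_0$.

Since $G$ and $a$ generate $\G$, we get $\G_0=\G$. The character $\omega$ is trivial, because $\G$ is simple and nonabelian. The vectors $v_{\delta(\g)}=u_\g$ span $\ell^2(\La)$, so $\delta$ is onto.
\end{proof}

\begin{proof}[Proof of Corollary \ref{D}]
There are $2^{\aleph_0}$ isomorphism classes of finitely generated groups, and a countable group has only countably many finitely generated subgroups. So Theorem \ref{A} produces $2^{\aleph_0}$ pairwise non-isomorphic groups. By the same theorem their factors are pairwise not stably isomorphic.

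a) Taking $\La=\G$ in Theorem \ref{A} shows that the fundamental group is trivial and that ${\rm Aut}(\G)\to{\rm Out}(L(\G))$ is onto. Suppose $\delta\in{\rm Aut}(\G)$ is implemented by a unitary of $L(\G)$. The Fourier support argument above, together with the icc property, shows that this unitary is a multiple of some $u_\g$. So the kernel is ${\rm Inn}(\G)$.

b) The group $\G$ has trivial amenable radical, so $C_r^*(\G)$ has a unique trace \cite[Theorem 1.3]{BKKO14}. Any isomorphism $C^*_r(\G)\cong C^*_r(\La)$ is therefore trace preserving and extends to $L(\G)\cong L(\La)$. Now apply Theorem \ref{A}.
\end{proof}

\begin{Remarks}
The groups in Theorem \ref{A} act on trees without a fixed point, so they do not have property (T). Our construction imposes infinitely many relations, and Theorem \ref{A} cannot hold as stated with finitely presented groups, since there are only countably many of them. The methods of this paper do not decide whether there is a finitely presented simple W$^*$-superrigid group, or a simple W$^*$-superrigid group with property (T).
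\end{Remarks}

\end{document}
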